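\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bu}{\mathbf u}
\newcommand{\bh}{\mathbf h}
\newcommand{\bw}{\mathbf w}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bV}{\mathbf V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\camp}{\mathcal L^{1,3+\beta}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\mean}[1]{\langle #1\rangle}
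\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Everywhere regularity for the generalized Stokes system]{Everywhere regularity for the generalized Stokes system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior $C^{1,\alpha}$ regularity for all weak solutions of the three-dimensional $p$-Stokes system and of the symmetric $p$-Laplace system with $\frac32\le p\le 3$. No smallness is assumed, and degenerate, singular and Orlicz-type laws are allowed. As consequences we obtain BMO and Campanato estimates for the stress and the pressure, and interior $C^{1,\alpha}$ regularity of steady generalized Navier--Stokes flows for $\frac95<p\le3$. This includes the Ladyzhenskaya--Smagorinsky model.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a domain. We are concerned with the interior regularity of weak solutions $\bu\in W^{1,\varphi}(\Omega)$, $\pi\in L^{\varphi^*}(\Omega)$ of the generalized Stokes system
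\begin{equation}\label{stokes}
-\dv\bA(\bD\bu)+\nabla\pi=-\dv\bG,\qquad \dv\bu=0\qquad\text{in }\Omega .
\end{equation}
Here $\bD\bu$ is the symmetric gradient of the velocity, $\pi$ is the pressure, $\bG$ is a given symmetric matrix field, and $\bA(Q)=\varphi'(|Q|)Q/|Q|$. Our structural hypothesis is
\begin{equation}\label{range}
\frac12\le\frac{s\varphi''(s)}{\varphi'(s)}\le 2\qquad\text{for all }s>0 .
\end{equation}
It holds for the power-law and Carreau models
\[
\bA(Q)=\mu_\infty Q+\nu(\kappa+|Q|)^{p-2}Q,\qquad \nu>0,\quad \kappa,\mu_\infty\ge0,\quad \tfrac32\le p\le 3 .
\]
We also treat the system without pressure and without constraint,
\begin{equation}\label{sym}
-\dv\bA(\bD\bu)=0\qquad\text{in }\Omega .
\end{equation}

System \eqref{stokes} describes slow steady flows of fluids with shear dependent viscosity. Exponents $p<2$ model shear thinning, and $p=3$ is the model of Smagorinsky and Ladyzhenskaya. System \eqref{sym} arises in plasticity. We refer to \cite{FS,Lad} for the background.

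Our main result is the following decay estimate, in which $\bV(Q)=\sqrt{\varphi'(|Q|)/|Q|}\,Q$.

\begin{theorem}\label{thm:main}
There are absolute constants $\gamma\in(0,\frac12)$ and $C$ with the following property. Assume \eqref{range}, and let $\bu$ be a weak solution of \eqref{stokes} with $\bG=0$, or of \eqref{sym}. Then for every ball $B\subset\Omega$ and every $\lambda\in(0,1]$
\begin{equation}\label{decay}
\fint_{\lambda B}|\bV(\bD\bu)-\mean{\bV(\bD\bu)}_{\lambda B}|^2dx\le C\lambda^{2\gamma}\fint_{B}|\bV(\bD\bu)-\mean{\bV(\bD\bu)}_{B}|^2dx .
\end{equation}
In particular, $\nabla\bu$, $\bA(\bD\bu)$ and $\pi$ belong to $C^{0,2\gamma/3}_\loc(\Omega)$.
\end{theorem}

It leads to estimates for general right-hand sides in the Campanato spaces $\camp$, which are $\BMO$ for $\beta=0$ and $C^{0,\beta}$ for $\beta>0$.

\begin{theorem}\label{thm:camp}
Assume \eqref{range} and let $0\le\beta<2\gamma/3$. If $\bu,\pi$ is a weak solution of \eqref{stokes} and $B$ is a ball of radius $R$ with $2B\subset\Omega$, then
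\begin{multline*}
\|\bA(\bD\bu)\|_{\camp(B)}+\|\pi\|_{\camp(B)}\\
\le C_\beta\Big(\|\bG\|_{\camp(2B)}+R^{-\beta}\fint_{2B}|\bA(\bD\bu)-\mean{\bA(\bD\bu)}_{2B}|\,dx\Big).
\end{multline*}
\end{theorem}

The planar versions of these estimates for \eqref{stokes} are due to Diening, Kaplick\'y and Schwarzacher \cite{DKS}; see \cite{KMS} for earlier planar $C^{1,\alpha}$ results. In \cite{DKS} the decay estimate \eqref{decay} is identified as the one missing step in dimensions $n\ge3$, and it is stated as an open problem with and without pressure. Theorem~\ref{thm:main} solves both versions of this problem in the physical dimension, in the range \eqref{range}. It does not cover $p<\frac32$ or $p>3$, and we do not claim that the range is optimal.

If $\bD\bu$ is replaced by $\nabla\bu$ in \eqref{sym}, everywhere regularity is Uhlenbeck's theorem \cite{Uhl}, extended to Orlicz growth in \cite{DSV}. Its proof uses that $\varphi(|\nabla\bu|)$ is a subsolution of a scalar equation, and this argument breaks down for the symmetric gradient. Some structure is needed, since minimizers of smooth uniformly convex functionals can be singular in three dimensions \cite{SY,MS}. For \eqref{stokes} and \eqref{sym} in three dimensions the literature provides partial regularity \cite{FS,AM,Br,CFI}, regularity for small data \cite{CG}, and Sobolev estimates for $\bV(\bD\bu)$ \cite{DK,BD,GP}. The closest result is that of Diening and Kaplick\'y \cite{DK}, who show $\bV(\bD\bu)\in W^{1,r}_\loc$ for some $r>2$. Continuity would require $r>3$.

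We prove instead a Morrey estimate for $\nabla\bV(\bD\bu)$. Singular weights and spherical harmonics are classical tools for this purpose, going back to Cordes \cite{Cor} and Koshelev \cite{Kos}. Their nearness conditions do not apply directly to \eqref{stokes}: for $p\neq2$ the viscosity does not stay between two positive constants, and the pressure prevents us from dividing the equation by it.

Our proof has two main ingredients. First, we modify $-|x|^{-1}\Delta\bu$ by a convolution in $\log|x|$ and obtain a test function whose gradient is exactly $|x|^{-3}\cM\nabla\bu$. Here $\cM$ is a symmetric operator that commutes with transposition and trace, so both the pressure and the vorticity drop out. Second, we show that the pairing of $\bA(\bD\bu)$ with $\cM\bD\bu$ is coercive, however much the viscosity varies. This uses that stress and strain rate are parallel, and it relies on a sharp Sobolev inequality on the sphere.

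Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and Theorem~\ref{thm:camp} in Section~\ref{sec:camp}. In Section~\ref{sec:NS} we add the convective term.

\section{Notation and auxiliary results}

\subsection{Notation}
We write $\mean f_B=\fint_Bf\,dx$, and $\lambda B$ is the concentric ball with $\lambda$ times the radius. The Campanato seminorm $\|f\|_{\camp(B)}$ is the supremum of $r^{-\beta}\fint_{B'}|f-\mean f_{B'}|\,dx$ over all balls $B'\subset B$, where $r$ is the radius of $B'$. The Gagliardo seminorm of $H^s$ is $[\,\cdot\,]_s$. Constants, including those in $\sim$, are absolute unless we indicate otherwise.

The unit sphere $\Sp\subset\R^3$ carries its \emph{normalized} measure. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Sp)$, and $\|\cdot\|_4$ for the norm of $L^4(\Sp)$. The operator $\Lambda=-\Delta_{\Sp}$ acts on Cartesian components. By $x=e^ty$ we identify $\R^3\setminus\{0\}$ with $\R\times\Sp$, and a dot denotes $\partial_t$.

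\subsection{The N-function and the stress tensor}
The following is assumed throughout the paper, and it is what we mean by assuming \eqref{range}.

\begin{assumption}\label{ass}
The function $\varphi\in C^1([0,\infty))\cap C^2((0,\infty))$ satisfies $\varphi(0)=\varphi'(0)=0$, $\varphi'>0$ on $(0,\infty)$, and the inequalities \eqref{range}.
\end{assumption}

Then $\varphi$ and its conjugate $\varphi^*$ satisfy the $\Delta_2$-condition, and $|\bV(Q)|^2\sim\varphi(|Q|)$. Let $\mu(s)=\varphi'(s)/s$. We call the law \emph{regular} if $\mu$ is constant near $0$ and near $\infty$. In that case $\bA$ and $\bV$ are $C^1$ and bi-Lipschitz.

Given a symmetric matrix field $D$, we always write
\[
S=\bA(D),\qquad V=\bV(D),\qquad E(t)=\|\dot V(t)\|^2+(V(t),\Lambda V(t)).
\]
Define $m>0$ on $(0,\infty)$ by $m\big(s\sqrt{\mu(s)}\big)=\sqrt{\mu(s)}$. Then
\begin{equation}\label{m}
S=m(|V|)\,V,\qquad D=\frac{V}{m(|V|)},\qquad |\vartheta|\le\frac13\quad\text{for }\vartheta(v):=\frac{vm'(v)}{m(v)} .
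\end{equation}
Indeed, $\vartheta=(q-1)/(q+1)$ with $q=s\varphi''(s)/\varphi'(s)$. For any derivative $\partial$ we obtain
\begin{equation}\label{diff}
\partial S\cdot\partial D=|\partial V|^2-\vartheta^2(\partial|V|)^2\ge\tfrac89|\partial V|^2 .
\end{equation}
Put $f^\pm_v(d)=m(v+d)^{\pm1}d$ for $v\ge0$, $d>0$, and $f_v^\pm(0)=0$. By \eqref{m},
\begin{equation}\label{fscale}
\lambda^{4/3}f_v^\pm(d)\le f_v^\pm(\lambda d)\le\lambda^{2/3}f_v^\pm(d)\qquad(0<\lambda\le1).
\end{equation}
The next lemma is a form of well-known inequalities, compare \cite[Lemma 2.5]{DKS}.

\begin{lemma}\label{lem:mon}
Let $P,Q$ be symmetric, $v=|\bV(P)|$ and $d=|\bV(P)-\bV(Q)|$. Then
\[
(\bA(P)-\bA(Q))\cdot(P-Q)\ge\tfrac89d^2,\quad |\bA(P)-\bA(Q)|\sim f^+_v(d),\quad|P-Q|\sim f^-_v(d).
\]
\end{lemma}

\begin{proof}
For the first claim integrate \eqref{diff} along the segment from $P$ to $Q$. The upper bounds follow from \eqref{m}, by the mean value theorem if $d\le v/2$ and by the triangle inequality otherwise. Since $f_v^+(d)f_v^-(d)=d^2$, the lower bounds follow from the upper bounds and the first claim.
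\end{proof}

We shall control all error terms by the following product estimate.

\begin{lemma}\label{lem:prod}
Let $\cO$ be a ball in $\R^3$ or a bounded cylinder $I\times\Sp$. Then $[S]_{1/2}[D]_{1/2}\le C_\cO[V]_{7/8}^2$ on $\cO$.
\end{lemma}

\begin{proof}
We only use \eqref{m}, so after rescaling $V$ and $m$ we may assume $\fint_\cO|V|^4=1$ and $m(1)=1$. Choose a unit matrix $V_0$ with $\mean V_\cO=|\mean V_\cO|V_0$. Then $|V_0-\mean V_\cO|^4\le\fint_\cO|V-\mean V_\cO|^4$. Since $H^{7/8}\subset L^4$, the function $w=|V-V_0|(1+|V|)$ satisfies $\|w\|_{L^2}\le C_\cO[V]_{7/8}$.

Let $F\in\{S,D\}$, let $x,x'\in\cO$, and put $d=|V(x)-V(x')|$, $M=\max\{|V(x)|,|V(x')|\}$. By Lemma~\ref{lem:mon},
\[
|F(x)-F(x')|^3\le C\max\{M,M^{-1}\}\,d^3\le Cd^2\big(w(x)+w(x')\big).
\]
For the last step consider the cases $M\le\frac12$, $\frac12\le M\le2$ and $M\ge2$. With $\varrho$ the distance between $x$ and $x'$, H\"older's inequality gives
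\[
[F]_{1/2}^2=\iint\frac{|F(x)-F(x')|^2}{\varrho^4}\le C\Big(\iint\frac{d^2}{\varrho^{19/4}}\Big)^{2/3}\Big(\iint\frac{w(x)^2}{\varrho^{5/2}}\Big)^{1/3}\le C_\cO[V]_{7/8}^2 .\qedhere
\]
\end{proof}

Let $|I|\ge1$. Rescaling $I$ to unit length changes all norms by at most a power of $|I|$. So if $S_0,D_0$ are the means of $S,D$ over a subcylinder of length at least one, then
\begin{equation}\label{prod}
\|S-S_0\|_{H^{1/2}(I\times\Sp)}\|D-D_0\|_{H^{1/2}(I\times\Sp)}\le C|I|^C\int_IE\,dt .
\end{equation}

\subsection{Fields on the sphere}
A rotation $O$ acts on vector fields on $\Sp$ by $F\mapsto OF(O^Ty)$ and on matrix fields by $F\mapsto OF(O^Ty)O^T$. A field has \emph{type} $j$ if it lies in the isotypic component of the $(2j+1)$-dimensional representation of $SO(3)$. It has \emph{degree} $l$ if its Cartesian components are spherical harmonics of degree $l$, so that $\Lambda=l(l+1)$.

The space $L^2(\Sp)$ is the orthogonal sum of the finite-dimensional spaces of fields of given type and degree. By the Clebsch--Gordan rule, $|j-l|\le1$ for vector fields and $|j-l|\le2$ for matrix fields. Transposition and $F\mapsto(\tr F)\mathrm{Id}$ preserve type and degree. Thus the symmetric matrix fields split orthogonally into \emph{modes}: trace-free modes $(j,l)$ with $|l-2|\le j\le l+2$, and pure trace modes with $j=l$.

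Let $\cK$ be the operator that vanishes on pure trace modes and acts on trace-free modes as the number
\[
\cK=\tfrac12\big(j(j+1)-l(l+1)\big)-3 .
\]

\begin{lemma}\label{lem:K}
If the law is regular and $D\in W^{1,2}(\Sp)$, then $(S,\cK D)=(V,\cK V)$.
\end{lemma}

\begin{proof}
Let $O_1,O_2,O_3$ be the standard basis of skew matrices. The action of the rotations is generated by $L_i+\Sigma_i$, where $L_iF=-(O_iy)\cdot\nabla F$ and $\Sigma_iF=O_iF-FO_i$ are commuting skew-adjoint operators. We have $-\sum(L_i+\Sigma_i)^2=j(j+1)$ and $-\sum L_i^2=\Lambda$. Moreover, $-\sum\Sigma_i^2$ equals $6$ on trace-free symmetric matrices and $0$ on $\mathrm{Id}$. Hence $\cK=-\sum\Sigma_iL_i$ and $(S,\cK D)=\sum(\Sigma_iS,L_iD)$. Now $\Sigma_iS=m\Sigma_iV$, while $L_iD-m^{-1}L_iV$ is pointwise a multiple of $V$. Since $\Sigma_iV\cdot V=0$, the claim follows.
\end{proof}

Let $F_l$ be the part of degree $l$ of $F$. We use Beckner's sharp inequality \cite{Bec}
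\begin{equation}\label{beckner}
\|F\|_4^2\le\sum_{l\ge0}(2l+1)\|F_l\|^2 .
\end{equation}
It passes from scalar functions to matrix fields by the triangle inequality in $L^2$.

In the spirit of Minty's parametrization of monotone graphs we define, for $\rho>0$,
\[
Y_\rho=\frac12\Big(\frac{S}{m(\rho)}+m(\rho)D\Big)=V\cosh\log\frac{m(|V|)}{m(\rho)} .
\]

\begin{lemma}\label{lem:Y}
Let $V\in W^{1,2}(\Sp)$ and $\hat\rho\ge\rho=\|V\|_4>0$. Then
\[
\|Y_\rho-V\|^2\le\tfrac1{480}(V,\Lambda V),\qquad\|Y_{\hat\rho}-Y_\rho\|^2\le\tfrac1{162}(\hat\rho-\rho)^2 .
\]
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{cosh}
\big(\cosh(\ell/3)-1\big)^2\le\tfrac1{240}\sinh^2\ell\qquad(\ell\in\R).
\end{equation}
With $\cosh(\ell/3)=1+s$, this reads $(2+s)(3+8s+4s^2)^2\ge240s$. The left side is at least $18+105s+224s^2+216s^3$, and $216s^3\ge18s-2$. So it suffices to note that $16-117s+224s^2>0$.

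Let $v=|V|$ and $\ell=\log(v/\rho)$. By \eqref{m}, $|Y_\rho-V|\le v(\cosh(\ell/3)-1)$. By \eqref{beckner},
\[
\|v\sinh\ell\|^2=\frac{\|v^2-\rho^2\|^2}{4\rho^2}=\tfrac12\big(\|V\|_4^2-\|V\|^2\big)\le\sum_l l\,\|V_l\|^2\le\tfrac12(V,\Lambda V).
\]
Together with \eqref{cosh} this gives the first estimate. For $s\ge\rho$ we have
\[
|\partial_sY_s|\le\frac v{3s}\sinh\frac{|\log(v/s)|}3\le\frac v{9s}\sinh|\log(v/s)|=\frac{|v^2-s^2|}{18s^2},
\]
and $\|v^2-s^2\|^2\le2s^4$. Thus $\|\partial_sY_s\|^2\le\frac1{162}$, which gives the second estimate.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

In this section a \emph{solution} is a weak solution of \eqref{stokes} with $\bG=0$, or of \eqref{sym}. In the second case we put $\pi=0$. We write $D=\bD\bu$ and $T=S-\pi\,\mathrm{Id}$. In both cases $\dv T=0$, and either $\pi$ or $\tr D$ vanishes identically. We also recall that
\begin{equation}\label{lap}
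\Delta\bu=2\dv D-\nabla\tr D .
\end{equation}

Until the last step of the proof \emph{the law is regular}. Then $\bu\in W^{2,2}_\loc$ and $T\in W^{1,2}_\loc$ by difference quotients. We use this only qualitatively: the constants in Subsections~\ref{ss:cacc}--\ref{ss:loc} do not depend on the law.

\subsection{Caccioppoli inequality}\label{ss:cacc}
Let $\cO$ be a ball or an annulus, $\cO'\Subset\cO$, and let $S_0$, $T_0$ be the means of $S$, $T$ over $\cO$. Ne\v cas' inequality for $\nabla\pi=\dv S$ and interior regularity for $\Delta\pi=\dv\dv S$ give
\begin{equation}\label{press}
\|T-T_0\|_{H^{1/2}(\cO')}\le C_{\cO,\cO'}\|S-S_0\|_{H^{1/2}(\cO)} .
\end{equation}
The following inequality is known when $\varphi''$ is almost monotone \cite{DK}. We include a proof which does not need this.

\begin{lemma}\label{lem:cacc}
If $\bu$ is a solution, $2B\Subset\Omega$ and $B$ has radius $R$, then
\[
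\int_B|\nabla V|^2dx\le CR^{-2}\int_{2B}|V-\mean V_{2B}|^2dx .
\]
\end{lemma}

\begin{proof}
Let $R=1$, and let $0\le\zeta\in C_c^\infty(\frac32B)$ equal $1$ on $B$. Multiplying $\dv T=0$ by $\zeta\Delta\bu$ gives
\[
\int\zeta\,\nabla S\cdot\nabla D\,dx=\int(T-T_0)\cdot\Big(\Delta\bu\otimes\nabla\zeta-\sum_i\partial_i\zeta\,\partial_iD\Big)dx .
\]
By \eqref{lap}, \eqref{press} and the duality of $H^{1/2}$ and $H^{-1/2}$, the right side is at most $C[S]_{1/2}[D]_{1/2}$, with seminorms on $2B$. So \eqref{diff}, Lemma~\ref{lem:prod} and interpolation yield, for every $\delta>0$,
\[
\int_B|\nabla V|^2dx\le\delta\int_{2B}|\nabla V|^2dx+C_\delta R^{-2}\int_{2B}|V-\mean V_{2B}|^2dx .
\]
By scaling this holds for all balls. The first term on the right is removed by the usual covering argument \cite[Lemma 0.5]{GM}.
\end{proof}

\subsection{The test function}
Put
\[
\sigma_0=1,\quad\sigma_1=2,\quad\sigma_j=\sqrt{j(j+1)+\tfrac32}\quad(j\ge2),\qquad k_j(t)=\tfrac12\sigma_je^{-\sigma_j|t|}.
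\]
We write $z=-\partial_t^2$, and $(z+\sigma_j^2)^{-1}$ means convolution with $\sigma_j^{-2}k_j$. On vector fields of type $j$ and degree $l$ define
\[
g=\frac{z+j^2}{z+\sigma_j^2}\quad(l=j-1),\qquad g=1\quad(l=j),\qquad g=\frac{z+(j+1)^2}{z+\sigma_j^2}\quad(l=j+1).
\]
Thus $g=1$ for $j=0$, and for $j\ge1$ the operator $g-1$ is convolution with $O(1/j)\,k_j$. On matrix fields of type $j$ and degree $l$ define
\[
\cM=\begin{cases}
(z+(j-2)^2)(z+j^2)/(z+\sigma_j^2),&l=j-2,\\
z+(j-1)^2,&l=j-1,\\
(z+j^2)(z+(j+1)^2)/(z+\sigma_j^2),&l=j,\\
z+(j+2)^2,&l=j+1,\\
(z+(j+1)^2)(z+(j+3)^2)/(z+\sigma_j^2),&l=j+2 .
\end{cases}
\]
On each mode, polynomial division gives numbers $\alpha$, $b$ with
\begin{equation}\label{Mform}
\cM=z+\alpha-b\,\frac z{z+\sigma_j^2},\qquad\text{and we put}\quad a=\Lambda-\cK-\alpha .
\end{equation}
For $j\ge2$ let $c_j=1-9/(4\sigma_j^2)\in[\frac7{10},1)$. The values are as follows, except that on pure trace modes $a$ is smaller by $3$.
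\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c|c}
\text{mode}&\alpha&a&b\\\hline
l=j-1&l^2&2&0\\
l=j+1&(l+1)^2&2&0\\
j=0,\ l=0,2&0,\ 9&3&0\\
j=1,\ l=1,3&1,\ 16&4&0\\
j\ge2,\ l=j-2&l(l-1)+5c_j-\frac72&\frac72-5c_j&5c_j\\
j\ge2,\ l=j&l(l+1)-\frac12-c_j&\frac72+c_j&-c_j\\
j\ge2,\ l=j+2&(l+1)(l+2)+5c_j-\frac72&\frac72-5c_j&5c_j
\end{array}
\]
Note that $(0,0)$ occurs only as a pure trace mode. We regard $\alpha$, $a$, $b$, $\sigma=\sigma_j$ and $k=k_j$ as operators acting mode by mode.

\begin{lemma}\label{lem:test}
Let $\bu\in W^{2,2}_\loc(\R^3)$ be affine outside a ball and $D=\bD\bu$. Put $W=|x|\Delta\bu$, $Z=-gW$ and $\bxi=|x|^{-2}Z$. Then, in the sense of distributions on $\R^3\setminus\{0\}$,
\begin{equation}\label{inter}
|x|^3\,\bD\bxi=\cM D .
\end{equation}
Moreover, for every constant symmetric matrix $T_0$,
\begin{equation}\label{const}
(T_0y,Z)=-\big(T_0,\dot D-b\sigma^{-2}k*\dot D\big).
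\end{equation}
\end{lemma}

\begin{proof}
Let $U=\bu/|x|$. The $W^{2,2}$ norm of $U$ on $(t,t+1)\times\Sp$ is $O(e^{|t|})$, and $\sigma_j\ge2$ for $j\ge1$. So all convolutions converge and $Z\in L^2_\loc$. It suffices to consider one component of $U$, of type $j$ and degree $l$.

The field $U\otimes y$ has type $j$, and it is the sum of two parts $\Pi_\pm U$ of degree $l\pm1$. For a spherical harmonic $F$ of degree $l$, the gradients of $|x|^lF$ and $|x|^{-l-1}F$ are homogeneous and harmonic, so they have degree $l-1$ and $l+1$ respectively. This shows $\nabla_\Sp=(l+1)\Pi_--l\,\Pi_+$. Therefore
\begin{align*}
\nabla\bu&=(\partial_t+l+2)\Pi_-U+(\partial_t+1-l)\Pi_+U,\\
|x|^3\nabla\bxi&=(\partial_t+l-1)\Pi_-Z+(\partial_t-l-2)\Pi_+Z,\\
Z&=-g\,(\partial_t+l+2)(\partial_t+1-l)U .
\end{align*}
So $|x|^3\nabla\bxi$ is obtained from $\nabla\bu$ by applying $g\,(z+(l-1)^2)$ to the part of degree $l-1$ and $g\,(z+(l+2)^2)$ to the part of degree $l+1$. For each of $l=j-1,j,j+1$ these operators agree with $\cM$. Hence $|x|^3\nabla\bxi=\cM\nabla\bu$. Since $\cM$ commutes with transposition, \eqref{inter} follows.

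Only $l=1$ contributes to the spherical means of $Z\otimes y$ and $\nabla\bu$. They are $-g\,\partial_t(\partial_t+3)\Pi_-U$ and $(\partial_t+3)\Pi_-U$. A constant symmetric matrix has components of type $0$ and $2$ only. For these types and $l=1$ we have $g=1-b/(z+\sigma_j^2)$, where $b=0$ and $b=\frac72$ are the values on the modes $(0,0)$ and $(2,0)$. This proves \eqref{const}.
\end{proof}

\subsection{Coercivity}
For two points $t<t'$ we abbreviate $F=F(t)$, $F'=F(t')$ and $k=k(t'-t)$. For a bounded interval $I$, the symbol $\iint_I$ denotes integration over $t<t'$ in $I$. The form associated with \eqref{Mform} is
\[
\cQ_I=\int_I\big[(\dot S,\dot D)+(S,\alpha D)\big]dt-\iint_I\big(S'-S,\,bk\,(D'-D)\big).
\]
The next estimate is the core of the proof. It does not use the equation.

\begin{proposition}\label{prop:coer}
Every symmetric $D\in W^{1,2}(I\times\Sp)$ satisfies $\cQ_I\ge\frac1{30}\int_IE\,dt$.
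\end{proposition}

\begin{proof}
\emph{Step 1: the leading terms.} Let $\cP$ act on fields of degree $l$ as $\frac32(1-(5/9)^l)$, and note that $\cP\le\Lambda/3$. If $p(y,\tilde y)>0$ is the Poisson kernel at radius $5/9$, then
\[
(S,\cP D)=\frac34\int_\Sp\int_\Sp p(y,\tilde y)\,(S(y)-S(\tilde y))\cdot(D(y)-D(\tilde y))\ge\frac89(V,\cP V)
\]
by Lemma~\ref{lem:mon}. This is an inequality of Stroock--Varopoulos type. Put $H=a+\cP$, so that $\alpha=\Lambda+\cP-\cK-H$. With \eqref{diff} and Lemma~\ref{lem:K} we obtain
\begin{equation}\label{step1}
\cQ_I\ge\int_I\Big[\tfrac89\|\dot V\|^2+\big(V,(\alpha+H-\tfrac4{27}\Lambda)V\big)\Big]dt-\cR,
\end{equation}
where
\[
\cR=\int_I(S,HD)\,dt+\iint_I\big(S'-S,\,bk\,(D'-D)\big).
\]
On modes with $b>0$ we have $H=\frac32\big(15/(2\sigma_j^2)-(5/9)^l\big)$. This is nonnegative, because $l\ge j-2$, $\sigma_2^2=\frac{15}2$ and $\sigma_{j+1}^2\le\frac95\sigma_j^2$ for $j\ge2$. The table now shows:
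\begin{itemize}
\item $0\le H\le6$ on all modes, $H\le\frac32$ if $b>0$, and $H\ge2|b|$ if $b<0$;
\item if $l=0$, then $H=\alpha=0$;
\item if $(j,l)=(3,1)$, then $H=0$ and $\alpha=\frac23$;
\item on the other modes with $l=1$, we have $b=0$, $H\le\frac{14}3$ and $\alpha=1$;
\item if $l\ge2$, then $\alpha\ge l(l-1)+\frac23$.
\end{itemize}
In the last four cases put $\omega=0,\,0,\,\frac13,\,\frac23$ respectively. Then
\begin{equation}\label{margin}
\alpha-\omega\ge\Lambda/3\quad\text{on all modes},\qquad\alpha-\omega\ge\Lambda/2\quad\text{if }l\ge3 .
\end{equation}

\emph{Step 2: the remainder on one mode.} Let $\rho(t)=\|V(t)\|_4$, $Y(t)=Y_{\rho(t)}(t)$ and $N=Y-V$. Where $V(t)=0$, all fields $Y_\rho(t)$ are understood to be zero. For a pair $t<t'$ let $\hat\rho=\max\{\rho(t),\rho(t')\}$. One of the fields $Y_{\hat\rho}(t)-Y(t)$ and $Y_{\hat\rho}(t')-Y(t')$ vanishes; call the other one $\Gamma$. By Lemma~\ref{lem:Y},
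\begin{equation}\label{NG}
\|N\|^2\le\tfrac1{480}(V,\Lambda V),\qquad\|\Gamma\|^2\le\tfrac1{162}\|V'-V\|_4^2 .
\end{equation}

For the rest of this step we fix a mode and replace $S,D,V,Y,N,\Gamma$ by their projections onto it. We claim that its contribution $\cR_*$ to $\cR$ satisfies
\begin{equation}\label{mode}
\cR_*\le\int_I\Big[(H+\omega)\|V\|^2+\tfrac{35}{54}\|\dot V\|^2+72\|N\|^2\Big]dt+25\iint_Ik\|\Gamma\|^2,
\end{equation}
where the last term is absent if $b=0$.

The inequality $(F,G)\le\frac14\|F/c+cG\|^2$, with $c=m(\rho)$ and with $c=m(\hat\rho)$, gives
\begin{equation}\label{minty}
(S,D)\le\|Y\|^2,\qquad(S'\pm S,D'\pm D)\le\big(\|Y'\pm Y\|+\|\Gamma\|\big)^2 .
\end{equation}
We shall also use that $(\sum s_i)^2\le(\sum w_i^{-1})\sum w_is_i^2$ for $w_i>0$. In particular,
\begin{equation}\label{young}
c\|Y\|^2\le\Big(c+\frac{c^2}{K-c}\Big)\|V\|^2+K\|N\|^2\qquad(0\le c<K).
\end{equation}

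If $b=0$, we apply \eqref{young} with $c=H$ and $K=72$. The quantity $H^2/(72-H)$ is less than $\frac13$ for $H\le\frac{14}3$ and less than $\frac23$ for $H\le6$. This gives \eqref{mode}.

If $b<0$, then $l\ge2$ and $|b|\le1$. With $q(t)=\int_Ik(t-s)\,ds\le1$ we can write
\[
\cR_*=\int_I(H-2|b|q)(S,D)\,dt+|b|\iint_Ik\,(S'+S,D'+D).
\]
Here $H-2|b|q\ge0$, and $(S'+S,D'+D)\le\frac{25}{12}(\|Y\|^2+\|Y'\|^2)+25\|\Gamma\|^2$. Hence
\[
\cR_*\le\int_I(H+\tfrac1{12})\|Y\|^2dt+25\iint_Ik\|\Gamma\|^2 .
\]
Now \eqref{young} with $c=H+\frac1{12}\le\frac{73}{12}$ and $K=72$ gives \eqref{mode}, since $\frac1{12}+c^2/(72-c)<\frac23$.

If $b>0$, define $\tilde b$ by $1/\tilde b=1/b-2/25$. By \eqref{minty},
\[
b\,(S'-S,D'-D)\le\tilde b\|V'-V\|^2+50\big(\|N\|^2+\|N'\|^2\big)+25\|\Gamma\|^2 .
\]
We have $\iint_Ik(\|N\|^2+\|N'\|^2)\le\int_I\|N\|^2$. Since $\int_0^\infty h^2k_j(h)\,dh=\sigma_j^{-2}$, we also have $\iint_Ik\|V'-V\|^2\le\sigma_j^{-2}\int_I\|\dot V\|^2$. For $j=2$ we find $\tilde b/\sigma_j^2=\frac{35}{54}$. For $j\ge3$ we have $\tilde b\le\frac{25}3$ and $\sigma_j^2\ge\frac{27}2$, so $\tilde b/\sigma_j^2\le\frac{50}{81}<\frac{35}{54}$. Finally we estimate $H(S,D)$ by \eqref{young} with $c=H\le\frac32$ and $K=22$, noting that $H^2/(22-H)\le\omega$. This completes the proof of \eqref{mode}.

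\emph{Step 3: summation.} Only types $j\ge2$ have $b\ne0$. For these and $h>0$,
\[
k_j(h)\le\bar k(h):=\frac12\Big(\sigma_2+\frac1h\Big)e^{-\sigma_2h},\qquad\int_0^\infty h\bar k\,dh=\frac1{\sigma_2},\qquad\int_0^\infty h^2\bar k\,dh=\frac15 .
\]
Let $d_l^2=\int_I\|\dot V_l\|^2dt$ and $v_l^2=\int_I\|V_l\|^2dt$. The integral of $\|V_l(t+h)-V_l(t)\|^2$ over $\{t:t,t+h\in I\}$ is at most $\min\{h^2d_l^2,\,2hd_lv_l\}$. Therefore $(2l+1)\iint_I\bar k\|V_l'-V_l\|^2$ is at most $d_l^2$ for $l\le2$. For $l\ge3$ it is at most
\[
d_l^2+\tfrac2{15}(2l+1)^2v_l^2\le d_l^2+l(l+1)v_l^2 .
\]
By orthogonality, \eqref{NG} and \eqref{beckner}, the last terms in \eqref{mode} add up to at most
\[
\frac{25}{162}\Big(\int_I\|\dot V\|^2dt+\sum_{l\ge3}l(l+1)v_l^2\Big).
\]
Since $\frac{25}{162}<\frac12-\frac13$, the sum over $l\ge3$ is absorbed by the stronger bound in \eqref{margin}. Combining \eqref{step1}--\eqref{mode}, we arrive at
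\[
\cQ_I\ge\Big(\frac89-\frac{35}{54}-\frac{25}{162}\Big)\int_I\|\dot V\|^2dt+\Big(\frac13-\frac4{27}-\frac{72}{480}\Big)\int_I(V,\Lambda V)\,dt .
\]
The two coefficients are $\frac7{81}$ and $\frac{19}{540}$, and both exceed $\frac1{30}$.
\end{proof}

\subsection{Localization}\label{ss:loc}
In this subsection $\bu$ is a solution in a neighbourhood of the closed unit ball, and $B_r=\{|x|<r\}$. Note that $\int_{B_r}|\nabla V|^2dx$ is a fixed multiple of $\int_{-\infty}^{\log r}e^tE\,dt$.

\begin{lemma}\label{lem:loc}
Let $0\le\eta\in C_c^\infty((-\infty,-3))$ be such that all sets $\{\eta>s\}$, $s>0$, are intervals. Then
\[
\int\eta E\,dt\le C\sum_{i\in\mathbb Z,\ i\le-3}\|\dot\eta\|_{C^1([i-1,i+1])}\int_{-\infty}^0e^{-|t-i|}E(t)\,dt .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: extension.} Let $\bu_0$ be the affine map for which $\bu-\bu_0$ and its gradient have mean zero on the annulus $\{-1<t<0\}$. We cut off $\bu-\bu_0$ inside this annulus. In the case of \eqref{stokes} we restore the constraint by the Bogovski\u\i{} operator of the annulus. This gives $\tilde\bu\in W^{2,2}_\loc(\R^3)$ with $\tilde\bu=\bu$ for $t\le-1$ and $\tilde\bu=\bu_0$ for $t\ge0$. By Korn's inequality, $\tilde D=\bD\tilde\bu$ satisfies
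\begin{equation}\label{ext}
\|\tilde D-D_0\|_{L^2((n,n+1)\times\Sp)}\le C\|D-D_0\|_{L^2((-1,0)\times\Sp)}
\end{equation}
for every constant matrix $D_0$ and all integers $n\ge-1$. Let $W,Z,\bxi$ be associated with $\tilde\bu$ as in Lemma~\ref{lem:test}.

\emph{Step 2: the identity.} We multiply $\dv T=0$ by $\eta\bxi$. By \eqref{inter},
\[
0=\int\eta\,(S,\cM\tilde D)\,dt+\int\dot\eta\,(Ty,Z)\,dt .
\]
The pressure has disappeared from the first integral because $\cM$ preserves trace-free fields. We insert \eqref{Mform} and use $z(z+\sigma^2)^{-1}F=F-k*F$. After symmetrization, the nonlocal term becomes
\[
-\iint_{t<t'}\big(\eta(t')S'-\eta(t)S,\,bk\,(\tilde D'-\tilde D)\big).
\]
Let $t^*=t'$ if $\eta(t')>\eta(t)$, and $t^*=t$ otherwise. Then
\[
\eta(t')S'-\eta(t)S=\min\{\eta(t),\eta(t')\}(S'-S)+S(t^*)\int_t^{t'}\dot\eta(s)\,ds .
\]
We integrate the term containing $z$ by parts and use the layer-cake formula. With Proposition~\ref{prop:coer} we obtain
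\begin{equation}\label{flux}
\frac1{30}\int\eta E\,dt\le\int_0^\infty\cQ_{\{\eta>s\}}\,ds=-\int\dot\eta\,\cF\,ds,
\end{equation}
where, for $s<-3$,
\[
\cF(s)=\big(T(s),\dot D(s)\big)+\big(T(s)y,Z(s)\big)-\iint_{t<s<t'}\big(T(t^*),\,bk\,(\tilde D'-\tilde D)\big).
\]
In the last integral $t^*<-3$, and $T$ can be replaced by $S$.

By \eqref{lap}, $\cF$ does not change if a constant is subtracted from $\tilde D$. Nor does it change if a constant symmetric matrix is subtracted from $T$. This follows from \eqref{const} and the identity
\[
\iint_{t<s<t'}k_j(t'-t)\big(F(t')-F(t)\big)=\sigma_j^{-2}(k_j*\dot F)(s).
\]

\emph{Step 3: the error terms.} By a partition of unity, $\dot\eta=\sum_{i\le-3}\phi_i$, where $\phi_i$ is supported in $[i-1,i+1]\cap\operatorname{supp}\eta$ and $\|\phi_i\|_{C^1}\le C\|\dot\eta\|_{C^1([i-1,i+1])}$. Fix $i$, and for integers $n\ge0$ put
\[
J_n=(i-n-2,i+n+2)\cap(-\infty,0).
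\]
We subtract from $S,T,\tilde D$ their means $S_0,T_0,D_0$ over $J_0\times\Sp$.

Split $Z=-W-(g-1)W$. The terms $(T-T_0,\dot D)$ and $((T-T_0)y,W)$ are local and contain one derivative of $D$. By $H^{1/2}$ duality, \eqref{press} and \eqref{prod}, they contribute at most $C\|\phi_i\|_{C^1}\int_{J_0}E$ to $|\int\phi_i\cF|$.

Let $\delta_j(t)$ be the $L^2(\Sp)$ norm of the part of type $j$ of $\tilde D(t)-D_0$. By \eqref{lap}, $W=(A_0\partial_t+A_1)(\tilde D-D_0)$. The operators $A_0$, $A_1$ are independent of $t$ and preserve the type, and on type $j$ their norms are at most $C$ and $C(1+j)$. Since $|\dot k_j|=\sigma_jk_j$, the part of type $j$ of $(g-1)W$ has norm at most $Ck_j*\delta_j$, and it vanishes for $j=0$.

Hence the two remaining terms of $\int\phi_i\cF$ are bounded by sums over $j\ge1$ of double integrals with kernel $k_j(t'-t)$. The integrands are products of $\delta_j$ with the norm of the part of type $j$ of $T-T_0$ (on $[i-1,i+1]$) or of $S-S_0$, each evaluated at $t$ or $t'$. The interval between $t$ and $t'$ meets $[i-1,i+1]$.

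On the region $n\le|t'-t|<n+1$, both points are within $n+2$ of $i$, and $k_j$ has mass at most $e^{-2n}$ there. We apply the Cauchy--Schwarz inequality, first to the integral and then to the sum over $j$. By \eqref{press}, \eqref{ext} and \eqref{prod}, this region contributes at most
\begin{multline*}
C\|\phi_i\|_{C^0}(n+1)e^{-2n}\|S-S_0\|_{H^{1/2}(J_n\times\Sp)}\|D-D_0\|_{L^2(J_n\times\Sp)}\\
\le C\|\phi_i\|_{C^0}(n+1)^Ce^{-2n}\int_{J_n}E\,dt .
\end{multline*}
Summing over $n$ and $i$ and using \eqref{flux} proves the lemma.
\end{proof}

\begin{corollary}\label{cor:morrey}
There is an absolute constant $\varepsilon\in(0,\frac12)$ such that, if
\begin{equation}\label{finite}
\int_{B_1}|x|^{\varepsilon-1}|\nabla V|^2dx<\infty,
\end{equation}
then $\int_{B_r}|\nabla V|^2dx\le Cr^{1+\varepsilon}\int_{B_1}|\nabla V|^2dx$ for all $r\le1$.
\end{corollary}

\begin{proof}
We may assume $t_0=\log r\le-5$. Let $w(t)=1/\cosh(\varepsilon(t-t_0))$. Then $|\dot w|+|\ddot w|\le2\varepsilon w$ and $w(s)\le e^{|t-s|/2}w(t)$. By \eqref{finite}, $\int_{-\infty}^0wE\,dt<\infty$.

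Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $(-\infty,-5]$ and $\zeta=0$ on $[-4,\infty)$. We apply Lemma~\ref{lem:loc} to $\eta(t)=w(t)\zeta(t)\zeta(-t-L)$ with $L$ large. The cut-off near $-L$ contributes at most $C\int_{-\infty}^0e^{-|t+L|/2}wE\,dt$, which tends to zero as $L\to\infty$. Since $w\le Cr^\varepsilon$ on $[-7,0]$, we obtain
\[
\int_{-\infty}^0wE\,dt\le C\varepsilon\int_{-\infty}^0wE\,dt+Cr^\varepsilon\int_{-\infty}^0e^tE\,dt ,
\]
with $C$ independent of $\varepsilon$. We fix $\varepsilon$ with $C\varepsilon\le\frac12$ and absorb the first term. The claim follows because $e^t\le rw(t)$ for $t\le t_0$.
\end{proof}

\subsection{The decay estimate}
By Campanato's theorem, if \eqref{decay} holds on all balls, then on every ball $B\subset\Omega$ of radius $R$
\begin{equation}\label{sup}
\sup_{\frac12B}|V-\mean V_B|+R^\gamma[V]_{C^{0,\gamma}(\frac12B)}\le C\Big(\fint_B|V-\mean V_B|^2dx\Big)^{1/2}.
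\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma=\varepsilon/2$. It suffices to consider balls $B\Subset\Omega$.

\emph{Step 1: regular laws.} Suppose that $|x-x_0|^{\varepsilon-1}|\nabla V|^2$ is locally integrable for every $x_0\in\Omega$. Then \eqref{decay} follows, with absolute constants, from Poincar\'e's inequality on $\lambda B$, Corollary~\ref{cor:morrey} rescaled to $\frac12B$, and Lemma~\ref{lem:cacc}. We verify this integrability by a continuity argument.

The viscosities $\mu^s$, $0\le s\le1$, define regular laws that satisfy \eqref{range}. For $s=0$ all solutions are smooth, so \eqref{decay} holds. Assume that \eqref{decay} holds for all solutions with viscosity $\mu^s$, and let $\bu$ be a solution with viscosity $\mu^{s'}$. On a ball $B$ let $\bh$ be the solution with viscosity $\mu^s$ and $\bh=\bu$ on $\partial B$. Testing with $\bu-\bh$ gives $\|\bD\bu-\bD\bh\|_{L^2(B)}\le C_\mu|s-s'|\,\|\bD\bu\|_{L^2(B)}$. With \eqref{sup} for $\bh$ we get
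\[
\int_{\lambda B}|\bD\bu|^2dx\le C_\mu\big(\lambda^3+|s-s'|^2\big)\int_B|\bD\bu|^2dx .
\]
If $|s-s'|$ is below a threshold that depends only on $\mu$, iteration gives $\int_{B_r(x_0)}|\bD\bu|^2=O(r^{3-\varepsilon/2})$. By Lemma~\ref{lem:cacc}, $\int_{B_r(x_0)}|\nabla V|^2=O(r^{1-\varepsilon/2})$, which implies the required integrability. So \eqref{decay} holds for $s'$, with the same absolute constants. We reach $s=1$ in finitely many steps.

\emph{Step 2: general laws.} Choose $\chi_n\in C_c((0,\infty))$ with $0\le\chi_n\le1$ and $\chi_n=1$ on $[\frac1n,n]$. Define $\mu_n$ by $\mu_n(1)=\mu(1)$ and $(\log\mu_n)'=\chi_n(\log\mu)'$. The corresponding laws are regular and satisfy \eqref{range}. Moreover, $\varphi_n\to\varphi$ and $\bV_n\to\bV$ locally uniformly, and $s^{3/2}\le C_\mu(1+\varphi_n(s))$.

Mollifying $\bu$ at scales that tend to zero slowly enough, we find smooth $\bw_n\to\bu$ in $W^{1,\varphi}(B)$ with $\int_B\varphi_n(|\bD\bw_n|)\to\int_B\varphi(|\bD\bu|)$. Let $\bu_n$ minimize $\int_B\varphi_n(|\bD\bw|)$ over $\bw\in\bw_n+W_0^{1,2}(B)$, subject to $\dv\bw=0$ in the case of \eqref{stokes}.

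The fields $V_n=\bV_n(\bD\bu_n)$ are bounded in $L^2(B)$, and by Step~1 they satisfy \eqref{decay} and \eqref{sup}. By Korn's inequality and Lemma~\ref{lem:mon}, a subsequence satisfies $\bu_n\rightharpoonup\bar\bu$ in $W^{1,3/2}(B)$ and $\bD\bu_n\to\bD\bar\bu$ locally uniformly. Fatou's lemma and minimality give
\[
\int_B\varphi(|\bD\bar\bu|)\le\liminf_n\int_B\varphi_n(|\bD\bu_n|)\le\limsup_n\int_B\varphi_n(|\bD\bu_n|)\le\int_B\varphi(|\bD\bu|).
\]
The field $\bar\bu-\bu\in W_0^{1,3/2}(B)$ has its symmetric gradient in $L^\varphi$. By dilation and mollification it is an admissible test function for the equation of $\bu$. Strict convexity now yields $\bD\bar\bu=\bD\bu$, and so the energies converge. Since $|V_n|^2\le3\varphi_n(|\bD\bu_n|)$, the generalized dominated convergence theorem gives $V_n\to V$ in $L^2(B)$. Thus \eqref{decay} passes to the limit.

Finally, $V\in C^{0,\gamma}_\loc$ and Lemma~\ref{lem:mon} give $S,D\in C_\loc^{0,2\gamma/3}$. Schauder estimates for \eqref{lap} and for $\Delta\pi=\dv\dv S$ give the same for $\nabla\bu$ and $\pi$.
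\end{proof}

\section{Campanato estimates}\label{sec:camp}

The passage from \eqref{decay} to Theorem~\ref{thm:camp} follows the comparison method of \cite{DKS0,DKS}. We use the reverse H\"older inequality \cite[Corollary 3.5]{DKS}, which holds in every dimension, as noted at the beginning of Section 3 there. It states that a weak solution of \eqref{stokes} satisfies, for every symmetric $P$ and every ball with $2B_0\subset\Omega$,
\begin{equation}\label{rev}
\fint_{B_0}|V-\bV(P)|^2dx\le C(\varphi^*)_{|\bA(P)|}\Big(\fint_{2B_0}|S-\bA(P)|\,dx+\|\bG\|_{\BMO(2B_0)}\Big).
\end{equation}
The shifted N-function in \eqref{rev} is convex, and by \cite[Lemma 2.5]{DKS} and Lemma~\ref{lem:mon} it satisfies
\begin{equation}\label{shift}
(\varphi^*)_{|\bA(P)|}\big(f^+_{|\bV(P)|}(d)\big)\sim d^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:camp}]
For a ball $B'\subset2B$ put
\[
\Phi(B')^2=\fint_{B'}|V-\mean V_{B'}|^2dx,\qquad X(B')=f^+_{|\mean V_{B'}|}\big(\Phi(B')\big).
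\]
We need two observations. Let $\fint_{B'}|V-\bV(P)|^2\le d^2$ and $v=|\bV(P)|$. Since $f_v^\pm(s)\le f_v^\pm(d)(1+(s/d)^{4/3})$, Lemma~\ref{lem:mon} gives
\begin{equation}\label{obs1}
\Big(\fint_{B'}|S-\bA(P)|^{3/2}\Big)^{2/3}\le Cf_v^+(d),\qquad\Big(\fint_{B'}|D-P|^{3/2}\Big)^{2/3}\le Cf_v^-(d).
\end{equation}
This does not use the equation. Next, $|\mean V_{B'}|+d\sim v+d$ and $\Phi(B')\le d$, so \eqref{fscale} gives
\begin{equation}\label{obs2}
X(B')\le C\big(\Phi(B')/d\big)^{2/3}f_v^+(d).
\end{equation}

We claim that for $0<\lambda\le\frac12$
\begin{equation}\label{iter}
X(\lambda B')\le C\lambda^{2\gamma/3}X(B')+C_\lambda\|\bG\|_{\BMO(B')} .
\end{equation}
We may assume $\Phi=\Phi(B')>0$. Choose $P$ with $\bV(P)=\mean V_{B'}$. Let $\bh$ solve the homogeneous system \eqref{stokes} in $B'$ with $\bh=\bu$ on $\partial B'$, and put $\Psi^2=\fint_{B'}|V-\bV(\bD\bh)|^2$. We test with $\bu-\bh$ and use the John--Nirenberg inequality and \eqref{obs1} for both $\bD\bu$ and $\bD\bh$. This gives
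\[
\Psi^2\le C\|\bG\|_{\BMO(B')}f_v^-(\Phi+\Psi)\le C\,\frac{\|\bG\|_{\BMO(B')}}{X(B')}\,\Phi^2\Big(1+\frac\Psi\Phi\Big)^{4/3}.
\]
So there is $\delta_\lambda>0$ such that $\|\bG\|_{\BMO(B')}\le\delta_\lambda X(B')$ implies $\Psi\le\lambda^2\Phi$. In this case \eqref{decay} and \eqref{sup} for $\bh$ yield
\[
\Phi(\lambda B')\le C\lambda^\gamma\Phi,\qquad\fint_{\lambda B'}|V-\bV(P)|^2dx\le C\Phi^2,
\]
and \eqref{iter} follows from \eqref{obs2} on $\lambda B'$. In the opposite case we use \eqref{obs2} with $d=\lambda^{-3/2}\Phi$ and get $X(\lambda B')\le C_\lambda X(B')\le C_\lambda\|\bG\|_{\BMO(B')}$. This proves \eqref{iter}.

Let $B'\subset B$ have radius $r\le R/2$, and let $B_0$ be the concentric ball of radius $R/2$. For $R/2<r\le R$ let $B_0=B'$. In both cases $2B_0\subset2B$. We fix $\lambda$ with $C\lambda^{2\gamma/3}\le\frac12\lambda^\beta$ and iterate \eqref{iter}, using \eqref{obs2} for intermediate radii. This gives
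\[
r^{-\beta}X(B')\le C_\beta\big(R^{-\beta}X(B_0)+\|\bG\|_{\camp(2B)}\big).
\]
Now choose $P$ with $\bA(P)=\mean S_{2B}$. By \eqref{obs2}, \eqref{rev} and \eqref{shift},
\[
X(B_0)\le C\fint_{2B}|S-\mean S_{2B}|\,dx+C\|\bG\|_{\BMO(2B)} .
\]
By \eqref{obs1}, $X(B')$ controls the $L^{3/2}$ mean oscillation of $S$ on $B'$. Since $\nabla\pi=\dv(S-\bG)$, Ne\v cas' inequality bounds that of $\pi$ by $C(X(B')+\|\bG\|_{\BMO(B')})$. The theorem follows.
\end{proof}

\section{An application to steady Navier--Stokes flows}\label{sec:NS}

We finally consider the system
\begin{equation}\label{NS}
-\dv\bA(\bD\bu)+\dv(\bu\otimes\bu)+\nabla\pi=-\dv\bG,\qquad\dv\bu=0\qquad\text{in }\Omega .
\end{equation}
As in \cite{DKS}, we regard it as \eqref{stokes} with the datum $\tilde\bG=\bG+\bu\otimes\bu$.

\begin{theorem}\label{thm:NS}
Assume \eqref{range} and $\liminf_{s\to\infty}\varphi(s)/s^p>0$ for some $p>\frac95$. Let $\bG\in C^{0,\beta}_\loc(\Omega)$ with $0<\beta<2\gamma/3$. Then every weak solution $\bu\in W^{1,\varphi}(\Omega)$ of \eqref{NS} satisfies
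\[
\bA(\bD\bu),\ \pi\in C^{0,\beta}_\loc(\Omega),\qquad\bu\in C^{1,\beta/2}_\loc(\Omega).
\]
\end{theorem}

\begin{proof}
We may assume $p<2$. Then $\varphi^*(s)\le C(1+s^{p'})$ and $2p'<3p/(3-p)$, so $\tilde\bG\in L^{\varphi^*}_\loc$. In this proof constants may depend on the data and on $\bu$. All estimates are meant for small balls $B_r$, locally uniformly in the centre. Consider the bound
\begin{equation}\label{M}
\fint_{B_r}|V|^2dx\le Cr^{-p\theta},
\end{equation}
which is trivially true for $\theta=3/p$.

If \eqref{M} holds with $\theta>0$, then Korn's inequality and summation over dyadic radii give $\fint_{B_r}|\nabla\bu|^p\le Cr^{-p\theta}$. If moreover $1<\theta\le3/p$, the Sobolev--Poincar\'e inequality gives in the same way $\fint_{B_r}|\bu|^{2p'}\le Cr^{2p'(1-\theta)}$. Hence
\[
\int_{B_r}\varphi^*(|\tilde\bG|)\,dx\le Cr^{3-p\tilde\theta},\qquad\tilde\theta=\frac{2(\theta-1)}{p-1}\le\theta-\frac{5p-9}{p(p-1)} .
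\]
We compare $\bu$ with the solution of the homogeneous Stokes system in $B_r$ that has the same boundary values. By Lemma~\ref{lem:mon}, Young's inequality and \eqref{sup}, for all $\delta,\lambda\in(0,1)$,
\[
\int_{B_{\lambda r}}|V|^2dx\le C(\lambda^3+\delta)\int_{B_r}|V|^2dx+C_\delta r^{3-p\tilde\theta}.
\]
The standard iteration lemma yields \eqref{M} with $\tilde\theta$ in place of $\theta$.

After finitely many steps \eqref{M} holds with some $\theta<1$; if the value $1$ occurs, we increase it slightly and take one more step. By Morrey's theorem $\bu$ is H\"older continuous, and so is $\tilde\bG$. Theorem~\ref{thm:camp} shows that $\bA(\bD\bu)$ is H\"older continuous. By Lemma~\ref{lem:mon}, $\bA^{-1}$ is locally $\frac12$-H\"older continuous, so \eqref{lap} gives $\bu\in C^1$. Thus $\tilde\bG\in C^{0,\beta}_\loc$, and repeating the last argument gives the stated exponents.
\end{proof}

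In particular, every steady weak solution of the Ladyzhenskaya--Smagorinsky model $\bA(Q)=(\nu_0+\nu_1|Q|)Q$, with $\nu_0\ge0$, $\nu_1>0$ and H\"older continuous $\bG$, has a locally H\"older continuous velocity gradient.

\end{document}
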